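\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\K}{\mathbb K}
\newcommand{\A}{\mathcal A}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lessapprox}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[Absence of wave breaking]{Absence of wave breaking in the fractional Korteweg--de Vries equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Solutions of the fractional Korteweg--de Vries equation with dispersion exponent $0<\alpha\le\frac12$ are expected to blow up, but it has been conjectured that they never form a shock. We prove this conjecture for $\alpha>\frac14$ on the line and for $\alpha>\frac13$ on the circle: a solution that stays bounded stays smooth. For $\frac{11}{25}<\alpha\le\frac12$, a bound in the energy space is enough. This gives global solutions below the $L^2$ norm of the ground state at $\alpha=\frac12$, global small solutions in an $L^2$-supercritical range, and orbital stability of periodic waves without an assumption of global well-posedness.
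\end{abstract}

\maketitle

\section{Introduction}

The competition between nonlinear steepening and weak dispersion is modeled by the fractional Korteweg--de Vries (KdV) equation
\begin{equation}\label{fkdv}
u_t+2uu_x-(D^\alpha u)_x=0,
\end{equation}
where $u$ is real and $D^\alpha$ has the symbol $|\xi|^\alpha$. We take $0<\alpha<1$ and $x\in\K$, where $\K=\R$ or $\K=\T:=\R/2\pi\mathbb Z$. The flow preserves the energy, the momentum and, on $\T$, the mass:
$$
E(u)=\frac12\int (D^{\frac\alpha2}u)^2dx-\frac13\int u^3dx,\qquad F(u)=\frac12\int u^2dx,\qquad M(u)=\int u\,dx .
$$
The equation is $L^2$-critical at $\alpha=\frac12$ and energy-critical at $\alpha=\frac13$.

For $u_0\in H^s(\K)$ with $s>\frac32$, the energy method \cite{ABFS,KP} gives a unique maximal solution $u\in C([0,T^*),H^s)$, and
\begin{equation}\label{bkm}
T^*<\infty\quad\Longrightarrow\quad\int_0^{T^*}\|u_x\|_{L^\infty}dt=\infty .
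\end{equation}
Dispersion was used to lower the required regularity in \cite{LPS,MPV1,MPV2}. This led to global smooth solutions for $\alpha>\frac67$ in \cite{MPV1} and for $\alpha>\frac23$ in \cite{MPV2}. For $\alpha\le\frac12$, these results give no continuation criterion in terms of the amplitude or the energy norm.

Two works motivate our study. Klein and Saut \cite{KS} found numerical evidence of blow-up for $\alpha\le\frac12$. The first conjecture in Section 2.1 of \cite{KS}, which they trace to a claim of Kuznetsov and Zakharov, is that for $0<\alpha<1$ no singularity is of the following kind.

\begin{definition}
A solution undergoes wave breaking if $T^*<\infty$ and $u$ is bounded on $[0,T^*)\times\K$.
\end{definition}

Wave breaking is classical for $\alpha=0$, and it also occurs for $-1<\alpha<0$ \cite{Hur,OP}.

Natali, Le and Pelinovsky \cite{NLP} constructed single-lobe periodic waves $\psi(x-ct)$ with zero mean for all $\alpha\in(\frac13,2]$ and $c>-1$. Their profiles solve
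\begin{equation}\label{wave}
D^\alpha\psi+c\psi-\psi^2+b(c)=0,\qquad b(c)=\pi^{-1}F(\psi).
\end{equation}
Call $\psi$ nondegenerate if the restriction of $\mathcal L=D^\alpha+c-2\psi$ to functions with zero mean has the kernel ${\rm span}(\psi')$. It is shown in \cite{NLP} that a nondegenerate wave with $b'(c)>0$ is spectrally stable. Its orbital stability is obtained there under the assumption that \eqref{fkdv} is globally well-posed, which is not expected to hold for $\alpha\le\frac12$.

Both works thus lead to the question of which norms must diverge when a solution blows up. Our main result is the following.

\begin{theorem}\label{main}
Let $s>\frac32$ and let $u\in C([0,T^*),H^s(\K))$ be a maximal solution of \eqref{fkdv} with $T^*<\infty$.
\begin{itemize}
\item[(a)] Let $\alpha\in(\frac14,1)$ if $\K=\R$ and $\alpha\in(\frac13,1)$ if $\K=\T$. Then
$$\limsup_{t\to T^*}\|u(t)\|_{L^\infty}=\infty,$$
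so wave breaking does not occur. The same holds for the $L^p$ norm with a finite $p=p(\alpha,s)$.
\item[(b)] Let $\alpha\in(\frac{11}{25},\frac12]$. Then $\limsup_{t\to T^*}\|u(t)\|_{H^{\alpha/2}}=\infty$.
\end{itemize}
\end{theorem}

Let $Q$ be the ground state of $D^{1/2}Q+Q=Q^2$ on $\R$, see \cite{FL}.

\begin{corollary}\label{global}
Let $u_0\in H^s(\K)$, $s>\frac32$. The solution is global if $\alpha=\frac12$ and $\|u_0\|_{L^2(\K)}<\|Q\|_{L^2(\R)}$. It is also global if $\alpha\in(\frac{11}{25},\frac12)$ and $\|u_0\|_{H^{\alpha/2}}$ is small enough.
\end{corollary}

\begin{corollary}\label{stable}
Let $\alpha\in(\frac{11}{25},\frac12]$ and let $\psi$ be a nondegenerate wave of \cite{NLP} with $b'(c)>0$. For every $\epsilon>0$ there is $\epsilon'>0$ with the following property. If $u_0\in H^s(\T)$, $s>\frac32$, and $\|u_0-\psi\|_{H^{\alpha/2}}<\epsilon'$, then the solution is global and
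$$\inf_{y}\|u(t)-\psi(\cdot+y)\|_{H^{\alpha/2}}<\epsilon\quad\mbox{for all }t.$$
\end{corollary}

\begin{remark}
Part (a) requires no smallness and no spatial decay beyond $H^s$. It covers the whole energy-subcritical range and, on the line, part of the energy-supercritical range. The conjecture of \cite{KS} remains open for smaller $\alpha$. The thresholds come from five-wave resonances, whose relative effect at frequency $N$ is estimated here by $N^{1-4\alpha}$ on $\R$ and by $N^{1-3\alpha}$ on $\T$. We do not know whether they are sharp.
\end{remark}

In Section \ref{s2}, we add three normal form corrections to frequency-localized densities, in the spirit of the modified energies of \cite{CKSTT}. The resonant terms that remain have a null structure. We derive it from symmetry alone, in a way that tolerates the singularity of $|\xi|^\alpha$.

In Section \ref{s3}, we bound these terms by bilinear space-time norms. In Section \ref{s4}, we estimate the bilinear norms and prove Theorem \ref{main}. The use of corrected densities and their translates in interaction Morawetz identities is due to Ifrim and Tataru \cite{IT1,IT2}, who treated small solutions of cubic equations, building on \cite{PV}. Our solutions are large and the equation is quadratic and quasilinear. To control the low frequencies, we use densities that coincide there with the conserved ones.

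In Section \ref{s5}, we prove the two corollaries.

\section{Balance laws via normal forms}\label{s2}

Here we construct local balance laws in three steps. We first fix a class of symbols, then show that symmetry forces these symbols to vanish at resonances, and finally solve the normal form equations.

Let $\A$ be the Wiener algebra of symbols $m(\xi)=\int e^{iy\cdot\xi}d\mathsf m(y)$ on $\R^n$, normed by the total variation of the measure $\mathsf m$. Linear substitutions do not increase this norm. Smooth functions belong to $\A$ locally, and so do $|p|^\beta$ and ${\rm sgn}(p)|p|^\beta$ for $\beta>0$. By Wiener's lemma, the same is true for the reciprocal of a non-vanishing element. We write $U^y=U(\cdot+y)$ and, on the line or on any circle,
$$
m[U]=\int U^{y_1}\cdots U^{y_n}\,d\mathsf m(y).
$$
Thus a product estimate that is uniform in translations of the factors applies to every symbol in $\A$.

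Put $\omega(p)=p|p|^\alpha$, $\xi_S=\sum_{j\in S}\xi_j$, $\sigma=\sum_j\xi_j$ and $\Omega=\sum_j\omega(\xi_j)$. If $U$ solves \eqref{fkdv} and $m$ is symmetric with compact support, then
\begin{equation}\label{dt}
\partial_xm[U]=i(\sigma m)[U],\qquad \partial_tm[U]=i(\Omega m)[U]-i(\D m)[U],
\end{equation}
where
$$
\D m(\xi_1,\dots,\xi_{n+1})=\frac2{n+1}\sum_{k<l}\xi_{kl}\,m\big(\xi_{kl},(\xi_j)_{j\ne k,l}\big).
$$
If $m$ is even, then $\D m$ is odd and symmetric. The divided difference
$$
[p,q]:=\frac{\omega(p)+\omega(q)}{p+q}=(1+\alpha)\int_0^1|rp-(1-r)q|^\alpha dr
$$
is even, belongs to $\A$ locally, and is smooth where $pq\neq0$. Note that $[p,0]=|p|^\alpha$.

\begin{definition}
Take a family of subsets of $\{1,\dots,n\}$, including $\emptyset$, any two of which are nested or disjoint. Its generators are the functions $[\xi_S,\pm\xi_{S'}]$ with $S,S'$ in the family. A symbol is simple if it is a quotient of two polynomials in these generators, with smooth real coefficients and a non-vanishing denominator. It is regular if it is locally a finite sum of simple symbols.
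\end{definition}

Regular symbols belong to $\A$ locally. Regularity is preserved by $\D$. Since singletons can be added to any family, it is also preserved by division by $\Omega$ where $\Omega\ne0$.

Near a given point $\xi^0$, we may discard the sets with $\xi^0_S\ne0$, because $[p,q]$ is affine in $|q|^\alpha$ with smooth coefficients near a point with $p\neq0=q$. We always do so, and then all generators vanish at $\xi^0$. We denote by $(f_1,\dots,f_k)$ the set of sums $\sum f_iR_i$ with $R_i$ regular near $\xi^0$.

\begin{lemma}\label{sym}
Let $R$ be odd, symmetric and regular, let $\sigma(\xi^0)=0$, and let $p,q>0$.
\begin{itemize}
\item[(i)] If the nonzero entries of $\xi^0$ have equal moduli, or if $\xi^0=(p,-p,q,-q)$, then $R\in(\xi_S:|S|\le2,\ \xi^0_S=0)$. Up to permutations, no new generators appear.
\end{itemize}
Suppose in addition that the generators at $\xi^0$ are among $|\xi_S|^\alpha$ with $|S|\le n-2$ and, if $n=5$, $[\xi_{kl},\xi_5]$.
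\begin{itemize}
\item[(ii)] If $\xi^0=(p,-p,0,0)$, then $R\in(\sigma,\xi_{34})$. The only new generator is $[\xi_3,\xi_4]$.
\item[(iii)] If $\xi^0=(p,-p,p,-p,0)$, then $R\in(\sigma,\xi_5,\xi_{12}\xi_{14})$. If $\xi^0=(p,-p,p,-p)$, then $R\in(\sigma,\xi_{12}\xi_{14})$. The coefficient of $\xi_{12}\xi_{14}$ involves only $|\xi_S|^\alpha$ with $|S|\le2$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\Gamma$ be the group of maps $g=\pm P$ that fix $\xi^0$, where $P$ is a permutation. Let $\Pi f$ be the average over $\Gamma$ of $\pm f\circ g$, with the sign of $g$. Then $R=\Pi R$, and $\Pi$ preserves each of the sets in the statement. So it is enough to consider $\Pi f$ for one simple term $f$.

The sets of its family cut $\{1,\dots,n\}$ into parts on which the entries of $\xi^0$ add up to zero. By the assumption on $\xi^0$, each part splits into blocks that are zero entries or pairs of opposite nonzero entries. Let $P$ exchange the two members of every pair, and put $\iota=-P\in\Gamma$. This map changes the sign of every block sum, so it fixes the generators. We have $\Pi f=\frac12\Pi f_1$ with $f_1=f-f\circ\iota$. The components of $\xi-\iota\xi$ are multiples of block sums. Hadamard's lemma, with the generators held fixed, now gives (i).

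For the other parts we use the identity
\begin{equation}\label{replace}
x[\ell,\ell']-x|x|^\alpha=(\ell-x)[\ell,-x]+\ell'|\ell'|^\alpha-(\ell-x+\ell')[\ell,\ell'].
\end{equation}
It shows that, in a symbol with the factor $x$, the generator $[\ell,\ell']$ may be replaced by $|x|^\alpha$ modulo $(\ell-x,\ell')$.

In (iii), we may take the pairs to be $\{1,2\}$ and $\{3,4\}$. Put $x=\xi_{12}$, $p'=\frac12(\xi_1-\xi_2)$ and $q'=\frac12(\xi_3-\xi_4)$. We work modulo $(\sigma,\xi_5)$, omitting $\xi_5$ if $n=4$. The map $\iota$ fixes $p',q'$ and reverses $x$. Every generator other than $|\xi_5|^\alpha$ has the form $[\ell,\ell']$ with $\ell\equiv x$ and $\ell'\equiv0$. Hence
$$
f_1\equiv x\,G(p',q',x,|x|^\alpha,|\xi_5|^\alpha),
$$
where $G$ is even in its third argument. Let $\tau\in\Gamma$ exchange the two pairs. Since $\xi_{34}\equiv-x$, another use of \eqref{replace} gives
$$
f_1+f_1\circ\tau\equiv x\big(G(p',q',\dots)-G(q',p',\dots)\big).
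$$
This is a multiple of $x(p'-q')\equiv\xi_{12}\xi_{14}$. Since $\Pi(f_1\circ\tau)=\Pi f_1$, (iii) follows.

In (ii), work modulo $(\sigma,\xi_{34})$, put $x=\xi_3$, and let $\tau$ exchange $\xi_3$ and $\xi_4$. Replacing $|\xi_4|^\alpha$ by $|x|^\alpha$ gives $f_1\equiv xG(p',x,|x|^\alpha,|\xi_{12}|^\alpha,|\xi_{34}|^\alpha)$, with $G$ even in its second argument. Hence $f_1+f_1\circ\tau\equiv0$.
\end{proof}

We now introduce the densities. Let $\varphi$ be a smooth even cutoff, equal to one on $[-1,1]$ and supported in $[-2,2]$. For $a\in(0,\frac1{100})$, choose real $\chi\in C_c^\infty(\frac14,4)$ and $\tilde\chi\in C_c^\infty(\frac a{16},8)$, equal to one on $[\frac12,2]$ and $[\frac a8,4]$ respectively. Set
$$
v=\chi(-i\partial_x)U,\qquad z=\tilde\chi(-i\partial_x)U,\qquad w_\nu=D^{\nu/2}\varphi(D/a)U,\quad\nu\in\{0,\alpha\}.
$$
A quadratic density $m_2[U]$, with $m_2$ symmetric, has the linear flux $j_2[U]$, where $j_2=[\xi_1,\xi_2]m_2$. We use five densities. The \emph{annular} ones are $|z|^2$, ${\rm Im}(\bar zz_x)$, and the density $\mathfrak q$ whose linear flux is $|v|^2$. The \emph{low} ones are $w_0^2$ and $w_\alpha^2$.

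The density $\mathfrak q$ is bilinear in $v,\bar v$, with a symbol in $\A$ independent of $a$. By homogeneity, the linear flux $\tilde\jmath_2[U]$ of $w_\nu^2$ is bilinear in $w_\nu$, with a symbol of norm $O(a^\alpha)$. We fix $a$ so small that, in space-time norms,
\begin{equation}\label{choice}
\sup_y\|\mathfrak q\,\tilde\jmath_2[U]^y\|_{L^1}\le\tfrac12\sup_y\|vw_\nu^y\|_{L^2}^2,
\end{equation}
and we put $\gamma=10^{-5}a$. A frequency is called \emph{large} if its modulus is at least $\gamma$.

The corrections depend on parameters $M_0\ge1/\gamma$, $N\in\{2,4,8,\dots\}$ and $\mu\in[N^{-\alpha},1]$. We use the partition of unity $\varphi_{1/N}=\varphi(N\cdot)$ and $\varphi_\lambda=\varphi(\cdot/\lambda)-\varphi(2\cdot/\lambda)$ for dyadic $\lambda>1/N$.

\begin{definition}\label{types}
Let $\xi^0\ne0$ and $\sigma(\xi^0)=0$. For a pair $(k,l)$ with $\xi^0_k$ large, a weight is the function
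\begin{itemize}
\item $1$, if $|\xi^0_k|>|\xi^0_l|>0$;
\item $\xi_{kl}$, if $\xi^0_l=-\xi^0_k$;
\item $|\xi_l|^{\alpha/2}$ or $\mu^{1/2}$, if $\xi^0_l=0$.
\end{itemize}
Let $S\in\A$ be supported within distance $10^{-3}ad$ of $\xi^0$, where $d$ is the smallest gap in the set $\{0,|\xi_1^0|,\dots,|\xi_n^0|\}$. The product of $S$ and one weight is of type I if $\xi^0$ has a large entry outside the pair. The product of $S$ and the weights of two disjoint pairs is of type II. In both cases, $\|S\|_\A$ is called the size.
\end{definition}

Note that $\xi_l$ is locally a multiple of $|\xi_l|^{\alpha/2}$ in $\A$.

\begin{proposition}\label{balance}
For each of the five densities, there are real compactly supported symbols $m_3,m_4,m_5$ and symbols $j_n,r_n$, $3\le n\le6$, of norm at most $C(M_0)\log^3N$ in $\A$, such that
\begin{equation}\label{law}
\partial_t\rho=\partial_xJ+\mathcal R,\qquad \rho=\sum_{n=2}^5m_n[U],\quad J=\sum_{n=2}^6j_n[U],\quad\mathcal R=-i\sum_{n=3}^6r_n[U].
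\end{equation}
They have the following properties.
\begin{itemize}
\item[(i)] We have $r_n=r_n^{\rm far}+r_n^{\rm near}$. On the support of $r_n^{\rm far}$, two variables have modulus at least $M_0$. The symbols $r_3^{\rm near}$ and $r_4^{\rm near}$ vanish, $r_5^{\rm near}$ is a sum of symbols of type II, and $r_6^{\rm near}$ is a sum of symbols of type I. Their total size is at most $C(M_0)\log^3N$, and their base points lie in a finite set independent of $N$ and $\mu$.
\item[(ii)] In the annular case, some variable has modulus at least $a/200$ on the supports of $m_n$ and $j_n$. For $n=3$, some variable is within $\gamma$ of a frequency occurring in the support of $m_2$. Two variables are large on the support of $m_n$, and three on the support of $r_n^{\rm far}$.
\item[(iii)] Near $(p,-p,0)$ with $0<p\le8$, we have $j_3=[\xi_1,\xi_2]m_3-G$, where $G=\frac23m_2(\xi_1,\xi_2)$ in the annular case, and $G\in|\xi_3|^{\nu/2}\A$ in the low case if $p\ge\frac14$.
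\end{itemize}
\end{proposition}

\begin{proof}
By \eqref{dt}, we have to solve successively
\begin{equation}\label{hom}
R:=\D m_{n-1}=\Omega m_n-\sigma j_n+r_n,\qquad n=3,4,5,6,\quad m_6=0.
\end{equation}
The part $(1-\varphi(\sigma/\gamma))R$ belongs to $\sigma\A$ and goes into $j_n$. With $\Phi=\prod_j\varphi(\xi_j/(10M_0))$, we set $r_n^{\rm far}=(1-\Phi)\varphi(\sigma/\gamma)R$. What is left has compact support.

It is therefore enough to solve \eqref{hom} near each point $\xi^0$ of this support. We multiply the local solutions by $\Phi\varphi(\sigma/\gamma)$ and by a partition of unity with supports of diameter less than $\gamma$. We then average over permutations and the change of sign, so that $m_n$ is even and symmetric.

If $\sigma(\xi^0)\ne0$, we take $j_n=-R/\sigma$. If $\sigma(\xi^0)=0$, $\Omega(\xi^0)\neq0$ and $n\le5$, we take $m_n=R/\Omega$. The other points are treated below, up to permutations.

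\smallskip\emph{Degree three.} Here $\xi^0=(p,-p,0)$, by the strict superadditivity of $\omega$ on $(0,\infty)$. We use the fact that
\begin{equation}\label{low3}
\xi_{12}|\xi_{12}\xi_3|^{\nu/2}+\xi_3|\xi_3|^\nu\in\sigma|\xi_3|^{\nu/2}\A\quad\mbox{locally},
\end{equation}
which follows from the integral formula for divided differences. Let $p>0$. The two terms of $R$ that merge $\xi_3$ with another variable are smooth, and their sum equals $\frac23\sigma m_2(\xi_1,\xi_2)$ at $\xi_3=0$. The third term vanishes in the annular case and is described by \eqref{low3} in the low case. Thus $R=\sigma G+\xi_3S$, with $G$ as in (iii) and $S$ affine in $|\xi_3|^\alpha$. With $W=[\xi_1,\xi_2]>0$, we have $\Omega=\sigma W-\xi_3(W-|\xi_3|^\alpha)$. So we take
$$m_3=-\frac{S}{W-|\xi_3|^\alpha},\qquad j_3=Wm_3-G.$$
The last relation is linear, so it survives the gluing. This gives (iii).

The point $\xi^0=0$ occurs only in the low case. By \eqref{low3}, equation \eqref{hom} holds on the cube $|\xi_j|\le a/2$ with $r_3=0$ and a constant $m_3$. We use this solution on the whole cube $|\xi_j|\le a/3$. Then $\D m_3$ is a smooth multiple of $\sigma$ for $|\xi_j|\le a/6$, so we can take $m_4,m_5,r_4,r_5,r_6$ to vanish for $|\xi_j|\le a/40$. Hence, for all five densities, the two largest entries of every base point below are large.

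The symbol $m_3$ is regular with generators $|\xi_j|^\alpha$.

\smallskip\emph{Degree four.} Now $R$ has the generators $|\xi_S|^\alpha$ with $|S|\le2$. By the strict superadditivity and convexity of $\omega$, the equations $\sigma=\Omega=0$ give $\xi^0=(p,-p,q,-q)$ with $0\le q\le p$. We have
$$\Omega=\sigma[\xi_1,\xi_2]-\xi_{34}\big([\xi_1,\xi_2]-[\xi_3,\xi_4]\big).$$
If $q<p$, the last bracket does not vanish, and $R\in(\sigma,\xi_{34})$ by Lemma \ref{sym}(i),(ii). If $q=p$, then $\Omega\equiv k\,\xi_{12}\xi_{14}$ modulo $\sigma$, where $k$ is smooth and $k(\xi^0)=\omega''(p)\ne0$, and Lemma \ref{sym}(iii) applies. In each case \eqref{hom} is solved with $r_4=0$. The symbol $m_4$ is regular with generators $|\xi_S|^\alpha$, $|S|\le2$, and $[\xi_k,\xi_l]$.

\smallskip\emph{Degree five.} Let $\sigma(\xi^0)=\Omega(\xi^0)=0$, and suppose first that the nonzero entries do not all have the same modulus. There are at least four of them, since three are never resonant. They cannot all have the same modulus $p$ with one exception. Indeed, the exception would equal $kp$ for an integer $k$ with $|k|\ge2$, and then $\Omega=\omega(kp)-k\omega(p)\ne0$.

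Order the entries by decreasing modulus. It follows that one of the choices
$$\{(1,3),(2,4)\},\qquad\{(1,4),(2,5)\},\qquad\{(1,2),(3,5)\}$$
consists of two pairs with weight $1$. The last one is needed only if $|\xi_2^0|=|\xi_3^0|$. So the localized $R$ is of type II, and we put it into $r_5$. Two resonant points remain.

At $(p,-p,0,0,0)$, Lemma \ref{sym}(i) gives $R\in(\sigma,\xi_3,\xi_4,\xi_5)$, whereas
$$\Omega=\sigma W-\sum_{k=3}^5\xi_k(W-|\xi_k|^\alpha).$$
Insert the partition $\prod_{k=3}^5\varphi_{\lambda_k}(\xi_k)$, which has $O(\log^3N)$ terms here. Consider a term in which, say, $\lambda_3$ is the largest scale. We eliminate $\xi_3$ from $R$ by means of $\Omega$, which defines the contributions to $m_5$ and $j_5$. The remainder is a combination of $\xi_4$ and $\xi_5$. Each $\varphi_\lambda(\xi_l)$ is a weight times a symbol of norm $O(\lambda^{-\alpha/2})$. Hence the term with $\xi_4$ is of type II, for the pairs $(1,3)$ and $(2,4)$, with size $O(\lambda_4(\lambda_3\lambda_4)^{-\alpha/2})=O(1)$. The term with $\xi_5$ is treated in the same way.

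At $(p,-p,p,-p,0)$, the generators of $R$ are those allowed in Lemma \ref{sym}(iii). Modulo $\sigma$, we have
$$\Omega\equiv k\,\xi_{12}\xi_{14}-\xi_5(W_1-|\xi_5|^\alpha),$$
where $k,W_1$ are smooth and $W_1(\xi^0)=\omega'(p)$. Eliminating $\xi_5$ gives a regular $m_5$ and a remainder $\xi_{12}\xi_{14}S$. Insert $\varphi_\lambda(\xi_{12})\varphi_{\lambda'}(\xi_{14})$, with $\lambda\ge\lambda'$ by symmetry. If $\lambda>1/N$, the resulting symbol is a bounded multiple in $\A$ of
$$\xi_{12}^2=\sigma\xi_{12}-\xi_{12}\xi_{34}-\xi_{12}\xi_5.$$
The first term goes into $j_5$, and the others are of type II. If $\lambda=1/N$, the symbol is a bounded multiple of $N^{-1}\xi_{12}$. It is of type II for the pairs $(1,2)$ and $(3,5)$, since $N^{-1}\le\mu^{1/2}$.

\smallskip\emph{Degree six.} Let $\sigma(\xi^0)=0$. If the nonzero moduli are not all equal, we pair a largest one with a smallest one, and the localized $R$ is of type I.

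If they are all equal, we use the proof of Lemma \ref{sym}(i). The terms of $R$ are simple symbols independent of $N$, possibly multiplied by factors $\varphi_\lambda(\xi_S)$, where $S$ is a singleton or the merged pair. Such a set $S$ can be added to the family. If $\xi_S^0=0$, the factor is invariant under $\iota$ and passes through the proof unchanged. If $\xi_S^0\neq0$, it is smooth near $\xi^0$ and vanishes there for small $\lambda$. Thus $R$ is a combination of variables $\xi_l$ with $\xi_l^0=0$ and of sums $\xi_{kl}$ over opposite entries, with coefficients of norm $O(\log^3N)$. These terms are of type I, except when $\xi^0_k,\xi^0_l$ are the only nonzero entries. In that case we first write $\xi_{kl}=\sigma-\sum_{j\ne k,l}\xi_j$.

\smallskip It remains to check (ii). The assertion for $n=3$ follows from the formula for $\D m_2$. Each step enlarges the supports by less than $\gamma$. By induction, on every support there is a set $S$ with $a/32\le|\xi_S|\le9$. Also, $|\sigma|\le2\gamma$ on the supports of $m_n$ and $r_n^{\rm far}$ for $n\ge3$. This gives the statements on $m_n$ and $j_n$. If only two variables were large at a point of the support of $r_n^{\rm far}$, then every $|\xi_S|$ would be at most $14\gamma$ or at least $M_0-4\gamma$, which is impossible.
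\end{proof}

\section{Multilinear estimates at a fixed frequency}\label{s3}

Here we set up the proof of Theorem \ref{main} by contradiction and estimate the source $\mathcal R$, assuming bilinear bounds.

Let $\kappa>0$ be small, depending on $\alpha$ and $s$, and put $p=1/\kappa$. Assume that $u$ is bounded on $[0,T^*)$, in $L^p$ in case (a) and in $H^{\alpha/2}$ in case (b). Since $F$ is conserved, a solution bounded in $L^\infty$ is covered by case (a). In both cases $u$ is bounded in $L^3\cap H^{\alpha/2}$, by the conservation of $E$ and $F$ or by the Sobolev embedding. Its Littlewood--Paley pieces $u_K$, $K=1,2,4,\dots$, satisfy
\begin{equation}\label{sup}
\|u_K\|_{L^\infty}\lesssim K^\kappa\ \mbox{ in case (a)},\qquad \|u_K\|_{L^\infty}\lesssim K^{\frac{1-\alpha}2}\ \mbox{ in case (b)}.
\end{equation}

For a constant $A$ and a large dyadic $\Lambda$, define the frequency envelope
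$$
e_N=\Lambda^{-\frac\alpha2-\kappa(k-1)}+AN^{-s},\qquad N=2^k\Lambda\ge1,\quad k\in\mathbb Z.
$$
We take $\Lambda^\kappa\ge4^s$. Then $\Lambda^{-\kappa}e_N\le e_{2N}\le2^{-s}e_N$, and $e_N\lesssim N^{-s}$ for $k\ge2+2s/\kappa$. The bootstrap assumption is
\begin{equation}\label{boot}
\|u_N(t)\|_{L^2}\le e_N\quad\mbox{for all }N\mbox{ and }0\le t\le t_1<T^* .
\end{equation}

We work at frequencies $N\ge2^{-k_*}\Lambda$, where $k_*$ depends only on $\alpha$ and is fixed in Section \ref{s4}. We write $f\la g$ if $f\le C'N^{C\kappa}g$, where $C$ depends only on $\alpha$ and $C'$ is independent of $N$, $\Lambda$ and $t_1$. This notation absorbs powers of $\log N$. The parameters are chosen in the order $k_*,\kappa,M_0,A,\Lambda$.

For a given $N$, consider the rescaled solution
$$U(t,x)=N^{-\alpha}u(N^{-1-\alpha}t,x/N).$$
It has the period $L=2\pi N$, and we set $L=\infty$ on the line. Put
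$$
T=N^{1+\alpha},\qquad\E=N^{1-3\alpha},\qquad h=N^{\frac12-\alpha}e_N,\qquad Y=T^{\frac12}h.
$$
From now on, $\|\cdot\|_q$ denotes the space-time norm over $0\le t\le t_1T$. We also set
$$
\begin{array}{c|ccc}
&\mbox{(a) on }\R&\mbox{(a) on }\T&\mbox{(b)}\\ \hline
\eps&N^{-\alpha}&N^{-\alpha}&\E^{1/2}\\
\theta_*&\eps&\eps^{1/2}&\max(\eps^3,N^{-1/2})\\
4\delta&4\alpha-1&3\alpha-1&\frac12\min(25\alpha-11,7\alpha-3)
\end{array}
$$
and $\mu=N^{\delta-\alpha}$. The hypotheses of Theorem \ref{main} say that $\delta>0$. In every case $T^{-1/2}\le\theta_*\le N^{-\delta}$, $\mu\le1$, and
\begin{equation}\label{num}
\E(1+T/L)\lesssim T\eps^2\theta_*^2,\qquad T\eps^3\theta_*^2=N^{-4\delta}.
\end{equation}

Write $U_\lambda=\varphi_\lambda(D)U$ and $U_{>\lambda}=(1-\varphi(4D/\lambda))U$. Fix $M_0$ so large that $e_K\lesssim K^{-s}$ for $K\ge M_0N/8$. At each time, \eqref{sup} and \eqref{boot} give
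\begin{gather}
\|U\|_{L^\infty}\la\eps,\qquad\|U_{>\gamma}\|_{L^2}\la h,\qquad h^2+\|U\|_{L^3}^3+N^{\nu-\alpha}\|D^{\frac\nu2}U\|_{L^2}^2\la\E,\label{basic}\\
T\|U_{>M_0}\|_{L^\infty}\lesssim N^{\frac32-s},\qquad T\|U_{>M_0}\|_{L^2}^2\lesssim\E.\label{tail}
\end{gather}
The bilinear norm at frequency $N$ is defined by
$$
\mathcal X_N=\sup_y\big(\|\partial_x(z\bar z^y)\|_2+\|vw_\alpha^y\|_2+\mu^{\frac12}\|vw_0^y\|_2\big).
$$
For $\beta\ge0$, we consider the estimate
\begin{equation}\label{hyp}
\mathcal X_N\la X:=\eps\theta Y,\qquad\theta=N^{-\beta}.
\end{equation}
By \eqref{basic}, it holds for $\beta=0$.

\begin{lemma}\label{multi}
Assume that $\theta\ge N^\delta\theta_*$ and that \eqref{hyp} holds at all dyadic frequencies above $\gamma N/16$. Then, at frequency $N$ and uniformly in translations,
\begin{equation}\label{tri}
\|U_{>\gamma}U^yU^{y'}\|_2\la N^{-\delta/3}X.
\end{equation}
For symbols $m$ of degree $n\ge5$, with size at most one and a fixed base point,
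\begin{equation}\label{typeest}
\|m[U]\|_1\la\eps^{n-5}N^{-\delta/3}X^2\ \mbox{ for type I},\qquad \|m[U]\|_1\la\eps^{n-4}X^2\ \mbox{ for type II}.
\end{equation}
The first bound also holds for quintic symbols of norm one supported near $(q,-q,0,0,0)$ with $q\ge\gamma$.
\end{lemma}

\begin{proof}
Given a base point, we may replace the $j$-th factor $U$ by its smooth frequency localization $f_j$ near $\xi_j^0$. Consider a pair $(k,l)$ as in Definition \ref{types}, and choose a dyadic $\lambda$ with $|\xi_k^0|/\lambda\in[\frac23,\frac43)$. After rescaling by $\lambda$ and up to conjugation, $f_k$ is an average of translates of $v$, and also of $z$, at the frequency $\lambda N$. Similarly, $f_l$ is an average of translates of $z$ or of $w_0$.

If the weight is $1$, the derivative in $\partial_x(z\bar z^y)$ or in $w_\alpha$ can be inverted, because the frequency on which it acts stays away from zero. Thus \eqref{hyp} shows, for each kind of weight, that the weighted product of $f_k$ and $f_l^y$ is $\la X$ in $L^2$. This proves the bound for type II. If $\xi_l^0=0$, it also gives
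\begin{equation}\label{lowdy}
\|f_k\,\varphi_\lambda(D)f_l^y\|_2\la(\lambda^\alpha+\mu)^{-1/2}X\quad\mbox{for every dyadic }\lambda\ge1/N.
\end{equation}
The bound for type I follows from the bound for one pair and \eqref{tri}.

Near $(q,-q,0,0,0)$, decompose the last three factors dyadically, and let $K/N$ be the smallest scale. Apply \eqref{lowdy} to the other two, and note that $\|u_K\|_{L^\infty}\lesssim K^{2\alpha/3}$ by \eqref{sup}. Each term is then
$$\la X^2K^{2\alpha/3}/(K^\alpha+N^\delta)\le N^{-\delta/3}X^2.$$

It remains to prove \eqref{tri}. In case (a), its left side is $\la\eps^2Y\le N^{-\delta}X$. In case (b), we claim that
\begin{equation}\label{trib}
\|U_1U_\lambda^yU_{\lambda'}^{y'}\|_2\la\eps^2\theta^{2/3}Y,\qquad1\ge\lambda\ge\lambda'\ge1/N.
\end{equation}
Following \cite{IT2}, we apply to $f=|z|^2$, at each time, the Gagliardo--Nirenberg inequalities
$$
\|f\|_{L^2}^2\lesssim\|f\|_{L^1}^{\frac43}\|f_x\|_{L^2}^{\frac23}+L^{-1}\|f\|_{L^1}^2,\qquad
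\|f\|_{L^3}^3\lesssim\|f\|_{L^1}^{\frac53}\|f_x\|_{L^2}^{\frac43}+L^{-2}\|f\|_{L^1}^3.
$$
Since $h\la\eps$ and $L^{-1}\le\theta^{2/3}$, integration in time yields
$$\|z\|_4^2\la\eps\theta^{1/3}Y,\qquad\|z\|_6^3\la\eps^2\theta^{2/3}Y.$$
This proves \eqref{trib} if $\lambda'>a/2$. For $\lambda\le a/2$, we have $\|U_1U_\lambda^y\|_2\la\lambda^{-\alpha/2}X$. For every $\lambda\le1$, we have $\|U_\lambda\|_\infty\lesssim\eps\lambda^{\alpha/2}$, by \eqref{sup} and $\alpha\le\frac12$. So if $\lambda\le a/2$, the product in \eqref{trib} is $\la\eps X=\eps^2\theta Y$. If $\lambda>a/2\ge\lambda'$, it is bounded both by $\eps^2\theta\lambda'^{-\alpha/2}Y$ and by $\eps^2\theta^{1/3}\lambda'^{\alpha/2}Y$, and we take the geometric mean. This proves \eqref{trib}.

In the original variables, \eqref{trib} bounds a product of three dyadic pieces with top frequency $K\ge\gamma N/8$ by $C'K^{C\kappa+1-\alpha-2\beta/3}e_K$. The sum over all pieces converges, since $e_{2K}\le2^{-s}e_K$. Hence the left side of \eqref{tri} is $\la\eps^2\theta^{2/3}Y\le(\theta_*/\theta)^{1/3}X$.
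\end{proof}

\begin{corollary}\label{source}
Under the assumptions of Lemma \ref{multi}, the annular densities satisfy
$$
\|\rho-m_2[U]\|_{L^\infty_tL^1_x}\la\eps h^2,\quad\|\rho\|_{L^\infty_tL^1_x}+\sup_t\Big|\int J\,dx\Big|\la h^2,\quad\|\mathcal R\|_1\la\eps X^2+N^{\frac32-s}h^2,
$$
and the low densities satisfy
$$
\|\rho\|_{L^\infty_tL^1_x}+\|J\|_{L^\infty_tL^1_x}\la N^{\alpha-\nu}\E,\qquad\|\mathcal R\|_1\la\eps X^2+\E.
$$
\end{corollary}

\begin{proof}
Split each factor $U$ into $U-U_{>\gamma}$, $U_{>\gamma}-U_{>M_0}$ and $U_{>M_0}$. If $k$ variables are large on the support of a symbol, only the terms with $k$ factors of the last two kinds survive. For an integral in $x$, only the support in $\{\sigma=0\}$ matters. The bounds on $\rho$ and $J$ thus follow from \eqref{basic} and Proposition \ref{balance}(ii).

The near sources are $\la\eps X^2$ by \eqref{typeest}. By \eqref{tail}, the far sources are $\la\|U_{>M_0}\|_\infty Y^2\lesssim N^{3/2-s}h^2$ in the annular case and $\la\|U_{>M_0}\|_2^2\lesssim\E$ in the low case.
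\end{proof}

\section{Continuation of smooth solutions}\label{s4}

Here we show that the estimate \eqref{hyp} improves itself, and then we close the bootstrap.

\begin{lemma}\label{improve}
Under the assumptions of Lemma \ref{multi}, $\mathcal X_N\la N^{-\delta/6}X$.
\end{lemma}

\begin{proof}
Take two balance laws \eqref{law}, the first of them annular, and define
$$
\mathcal B_y(\rho,\tilde\rho)=\iint(J\tilde\rho^y-\rho\tilde J^y)\,dx\,dt.
$$
Let $\mathsf k$ satisfy $|\mathsf k|\le1$ and $\mathsf k'=L^{-1}-\delta_0$, where $\delta_0$ is the Dirac mass. It is a step function on the line and a sawtooth on the circle. Differentiating $\iint\mathsf k(x-x')\rho(x)\tilde\rho^y(x')\,dx\,dx'$ in time gives
\begin{multline*}
\int(J\tilde\rho^y-\rho\tilde J^y)dx-\frac1L\Big(\int J\int\tilde\rho-\int\rho\int\tilde J\Big)\\
+\iint\mathsf k(x-x')\big(\mathcal R(x)\tilde\rho^y(x')+\rho(x)\tilde{\mathcal R}^y(x')\big)dx\,dx'.
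\end{multline*}
We name each corrected density by its quadratic part and consider the three quantities
\begin{equation}\label{three}
\mathcal B_y({\rm Im}\,\bar zz_x,|z|^2)-\mathcal B_y(|z|^2,{\rm Im}\,\bar zz_x),\qquad\mathcal B_y(\mathfrak q,w_\alpha^2),\qquad\mu\,\mathcal B_y(\mathfrak q,w_0^2).
\end{equation}
By Corollary \ref{source} and \eqref{num}, each of them has modulus
\begin{equation}\label{mor}
\la N^\delta\E\big((1+T/L)h^2+\eps X^2\big)\lesssim N^\delta\eps^2\theta_*^2Y^2+N^{-3\delta}X^2\lesssim N^{-\delta}X^2.
\end{equation}
We show that their terms of degree at least five are $\la N^{-\delta/3}X^2$, and that their quartic terms control $\mathcal X_N^2$. All symbols are now evaluated at zero total frequency.

\smallskip\emph{Degree at least six.} By Proposition \ref{balance}(ii), two variables are large. Two applications of \eqref{tri} give the required bound.

\smallskip\emph{Degree five.} If some variable has modulus at least $10M_0$, then two have modulus at least $M_0$, and the annular factor provides a third large variable. By \eqref{tail}, this region contributes $\la\eps^2Y^2/T\le N^{-2\delta}X^2$.

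We cover the remaining compact region by finitely many small neighborhoods of base points. If the nonzero moduli at the base point are not all equal, the symbol is of type I. The points $(q,-q,0,0,0)$ are covered by Lemma \ref{multi}. So we are left with the points that have four entries $\pm q$ and one zero entry.

At such a point the quadratic factor is annular. Indeed, if it were low, we would have $q\le2a$, and the cubic factor of $\mathfrak q$ would vanish. Hence the quadratic factor is evaluated near $(q,-q)$ and the cubic one near $(q,-q,0)$. Mark the quadratic factor by a prime, and let $W$ and $W'$ be the divided differences of the two nonzero pairs. By Proposition \ref{balance}(iii), the symbol is, up to sign and translation,
$$
j_3m_2'-m_3j_2'=(W-W')m_3m_2'-Gm_2'.
$$
The smooth function $W-W'$ vanishes on the line $\{(q,-q,q,-q)\}$. It is therefore a combination of sums $\xi_{kl}$ over opposite entries, and the first term is of type I.

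In the first quantity of \eqref{three}, the two terms $Gm_2'$ with the same translated factor are smooth and cancel on this line. So their difference is of type I. In the other two quantities, $G$ and $\mu G$ contain the weights $|\xi_3|^{\alpha/2}$ and $\mu^{1/2}$ respectively. In all cases \eqref{typeest} applies.

\smallskip\emph{Degree four.} For the last two quantities, the quartic part of $\mathcal B_y(\mathfrak q,w_\nu^2)$ is
$$\|vw_\nu^y\|_2^2-\iint\mathfrak q\,\tilde\jmath_2[U]^y\,dx\,dt.$$
By \eqref{choice}, its supremum in $y$ is at least $\frac12\sup_y\|vw_\nu^y\|_2^2$.

For the first quantity, let $\xi,-\xi',\eta,-\eta'$ be the frequencies of $z,\bar z,z^y,\bar z^y$. Then $d:=\xi-\eta'=\xi'-\eta$, and the symbol is
$$
\big([\xi,-\xi']-[\eta,-\eta']\big)\frac{\xi+\xi'-\eta-\eta'}2=(1+\alpha)\,d^2\int_0^1\frac{p_r^\alpha-q_r^\alpha}{p_r-q_r}\,dr,
$$
where $p_r=r\xi+(1-r)\eta'>0$ and $q_r=r\xi'+(1-r)\eta>0$. We use Loewner's formula
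$$
\frac{p_r^\alpha-q_r^\alpha}{p_r-q_r}=\frac{\sin\pi\alpha}\pi\int_0^\infty\frac{\tau^\alpha\,d\tau}{(\tau+p_r)(\tau+q_r)}.
$$
It shows that the quartic part is a positive multiple of
$$
\mathcal Q_y=\int_0^1\int_0^\infty\tau^\alpha\|\partial_xB_{\tau,r}(z,\bar z^y)\|_2^2\,d\tau\,dr,
$$
where $B_{\tau,r}$ is the bilinear multiplier with the symbol $(\tau+p_r)^{-1}$. For $\tau\in[1,2]$ and $r\in[0,1]$, cut off the symbols $\tau+p_r$ smoothly outside the frequency support. Their kernels have a common integrable majorant $g$, so that
$$
\|\partial_x(z\bar z^y)\|_2^2\lesssim\iint g(y_1,y_2)\|\partial_xB_{\tau,r}(z,\bar z^{y+y_2-y_1})\|_2^2\,dy_1\,dy_2.
$$
Averaging in $\tau$ and $r$ gives $\sup_y\|\partial_x(z\bar z^y)\|_2^2\lesssim\sup_y\mathcal Q_y$.

Together with \eqref{mor}, these bounds give $\mathcal X_N^2\la N^{-\delta/3}X^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
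We start from $\beta=0$ and apply Lemma \ref{improve} until $\theta=N^\delta\theta_*$. The number of steps depends only on $\alpha$, and each step raises the lowest admissible frequency by a fixed factor. We fix $k_*$ so that, at the end, Lemma \ref{multi} applies with this $\theta$ for every $N\ge\Lambda$. By \eqref{num}, we then have $\eps X^2=N^{-2\delta}h^2$.

Integrate the balance law for $|z|^2$ and use Corollary \ref{source}. For $N\ge\Lambda$, this gives
$$
\|z(t)\|_{L^2}^2\le\|z(0)\|_{L^2}^2+C'N^{C\kappa}\big(\eps+N^{-2\delta}+N^{\frac32-s}\big)h^2.
$$
We fix $\kappa$ so small that the coefficient of $h^2$ tends to zero as $N\to\infty$. In the original variables, for $N\ge\Lambda$ and $\Lambda$ large,
$$
\|u_N(t)\|_{L^2}\le C_0N^{-s}\|u_0\|_{H^s}+\tfrac14e_N,
$$
where $C_0$ depends only on $s$ and the cutoffs. With $A=1+4C_0\|u_0\|_{H^s}$, the right side is at most $\frac12e_N$.

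For $N=2^k\Lambda$ with $k<0$, the bound in $H^{\alpha/2}$ gives $\|u_N\|_{L^2}\lesssim2^{|k|}\Lambda^{-\alpha/2}\le\Lambda^{-\kappa}e_N$. So for $\Lambda$ large, independently of $t_1$, the assumption \eqref{boot} implies the same bound with $\frac12e_N$.

The improved bound holds at $t=0$, and $\sup_N\|u_N(t)\|_{L^2}/e_N$ is continuous in $t$ because $u\in C([0,T^*),H^s)$. Hence \eqref{boot} holds on $[0,T^*)$. Therefore
$$\sup_{t<T^*}\|u_x(t)\|_{L^\infty}\lesssim\sum_NN^{3/2}e_N<\infty,$$
which contradicts \eqref{bkm}.
\end{proof}

\section{Global existence and orbital stability}\label{s5}

Here we prove the corollaries. By Theorem \ref{main}(b) and the symmetry $(t,x)\mapsto(-t,-x)$, it is enough to obtain the bounds in $H^{\alpha/2}$ on $[0,T^*)$.

\begin{proof}[Proof of Corollary \ref{global}]
The Sobolev embedding gives $E(u)+F(u)\ge c_1\|u\|_{H^{\alpha/2}}^2-c_2\|u\|_{H^{\alpha/2}}^3$ with $c_1>0$. By continuity in time, small solutions stay small.

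Let $\alpha=\frac12$. On $\R$, the ground state optimizes the Gagliardo--Nirenberg inequality \cite{FL}. By the Pohozaev identities, this inequality reads
$$
\|f\|_{L^3}^3\le C_Q\|f\|_{L^2}\|D^{\frac14}f\|_{L^2}^2,\qquad C_Q=\frac3{2\|Q\|_{L^2}}.
$$
Hence $E(u)\ge\frac12(1-\|u_0\|_{L^2}/\|Q\|_{L^2})\|D^{1/4}u\|_{L^2}^2$, which gives the bound.

On $\T$, take $\zeta\in C_c^\infty(-\pi,\pi)$ with $0\le\zeta\le1$ and $\int\zeta^3dx\ge2\pi(1-\epsilon)$. Apply the inequality to $\zeta u^y$ and average over $y\in\T$. Since $\|D^{1/4}(\zeta e^{ikx})\|_{L^2(\R)}^2\le2\pi|k|^{1/2}+C_\epsilon$, we obtain
$$
(1-\epsilon)\|u\|_{L^3}^3\le C_Q\|u\|_{L^2}\big(\|D^{\frac14}u\|_{L^2}^2+C_\epsilon\|u\|_{L^2}^2\big).
$$
For small $\epsilon$, the conservation of $E$ and $F$ again bounds $\|u\|_{H^{1/4}}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{stable}]
By Lemma 4.1 and Corollary 4.2 in \cite{NLP} and their proofs, the restriction of $\mathcal L$ to $\{1,\psi\}^\perp$ is nonnegative and has the kernel ${\rm span}(\psi')$. Since $\mathcal L$ has compact resolvent, there are $c_1,K>0$ such that
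$$
\tfrac12\langle\mathcal Lw,w\rangle+K\big(\langle w,\psi\rangle^2+\langle w,1\rangle^2\big)\ge c_1\|w\|_{H^{\alpha/2}}^2\quad\mbox{for all }w\perp\psi'.
$$
Put $G=E+cF+b(c)M$, so that $G'(\psi)=0$ by \eqref{wave}. The functional
$$
V(u)=G(u)-G(\psi)+K\big((F(u)-F(\psi))^2+M(u)^2\big)
$$
is conserved, translation invariant, and continuous on $H^{\alpha/2}$.

If $u$ is close to the orbit of $\psi$ in $H^{\alpha/2}$, a translate of $u$ has the form $\psi+w$, where $w\perp\psi'$ is small. Then $V(u)\ge c_1\|w\|_{H^{\alpha/2}}^2-C\|w\|_{H^{\alpha/2}}^3$. Since $V(u_0)\to0$ as $\epsilon'\to0$, continuity in time keeps $u(t)$ within $\epsilon$ of the orbit on $[0,T^*)$. Theorem \ref{main}(b) then gives $T^*=\infty$.
\end{proof}

\end{document}
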